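\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ep}{\varepsilon}

\title{The generalized Bogomolov--Gieseker inequality over singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a projective scheme of dimension $n\geq 3$, with arbitrary
singularities, over an algebraically closed field $k$. When $n=3$ or
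$\mathrm{char}(k)=0$, we prove that tilt semistable objects on $X$ satisfy the
Bayer--Macr\`i--Toda inequality with a correction term. The same holds for
modules over any coherent sheaf of algebras on $X$. For $n=3$ the correction is
explicit and depends only on the Castelnuovo--Mumford regularity.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a projective scheme of dimension $n\geq 3$ over an algebraically
closed field $k$, and let $H$ be an ample line bundle. We do not assume that $X$
is normal, reduced or Cohen--Macaulay. An object $E$ of
$D^b(X)=D^b(\Coh(X))$ need not have Chern classes, but it has a Hilbert
polynomial
$$\chi(E\otimes H^{l})=\sum_{i=0}^n u_i(E)\frac{l^{n-i}}{(n-i)!}.$$
Given a real number $\ep$, we use in place of the twisted Chern character the
numbers $w_i^\beta(E)$, for $\beta\in\mathbb R$, defined by
$$\sum_{i=0}^3 w^\beta_i x^i\equiv e^{-\beta x-\ep x^2/2}\sum_{i=0}^3u_ix^i \pmod{x^4}.$$
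The discriminant
$\Delta=(w_1^\beta)^2-2w_0w_2^\beta=u_1^2-2u_0u_2+\ep u_0^2$ does not depend on
$\beta$.

Recall that the slope of a sheaf is $u_1/u_0$. We call $\ep$ \emph{admissible}
if there is $\ep_0<\ep$ such that $u_1^2-2u_0u_2+\ep_0u_0^2\geq 0$ for all slope
semistable sheaves. Every large $\ep$ is admissible (Lemma 1). Tilting $\Coh(X)$
at the slope $\beta$ gives an abelian category $\Coh^\beta(X)$. For admissible
$\ep$ and $\alpha>0$, tilt semistability in this category is defined by the
function
$$\nu_{\alpha,\beta}=\frac{w_2^\beta-\frac{\alpha^2}{2}w_0}{w_1^\beta}$$
(see Definition 2 in Section 2).

Bayer, Macr\`i and Toda \cite{BMT} conjectured an upper bound for the third
Chern character of tilt semistable objects on a smooth threefold. It was proved
for $\PP^3$ by Macr\`i \cite{Ma} and later in many other cases (see for instance
\cite{BMS}). Schmidt \cite{Sch} showed that it fails in general, and a version
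with a correction term was proposed in \cite{BMSZ}. Following C.~Li's
construction of stability conditions \cite{Li}, the corrected inequality was
recently proved by Li, Liu, Perry and Zhao \cite{LLPZ} for all smooth projective
varieties in characteristic zero; see also \cite{CF} and \cite{O} for related
results on smooth threefolds. The proof in \cite{LLPZ} uses the canonical
filtration attached to the Frobenius morphism of a smooth variety, and lets the
characteristic tend to infinity. Tilt stability on singular schemes was developed
by Liu and Mao \cite{LM}. As far as we know, it has remained open whether the
corrected inequality holds on every singular variety, even for threefolds. In
this note we prove the following theorem.

\begin{thm}
Let $(X,H)$ be a polarized projective scheme of dimension $n\geq3$ over $k$, and
assume that $n=3$ or $\mathrm{char}(k)=0$. For every admissible $\ep$ there is a
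constant $C$ such that, for all $\alpha>0$ and $\beta\in\mathbb R$, every
$\nu_{\alpha,\beta}$-semistable object of $\Coh^\beta(X)$ satisfies
$\Delta\geq0$ and
\begin{equation}\label{main}
\alpha^2\Delta+4(w_2^\beta)^2-6w_1^\beta\bigl(w_3^\beta-C\sqrt{\Delta}\bigr)\geq 0.
\end{equation}
If $n=3$, $H$ is very ample and $\sO_X$ is $(m-1)$-regular with $m\geq1$, one can
take
$$\ep=5m^2-\tfrac13,\qquad C=72m^2.$$
All of this remains true when $\sO_X$ is replaced by a coherent, not necessarily
commutative, $\sO_X$-algebra $\sB$, and sheaves by $\sB$-modules.
\end{thm}

For objects with $\nu_{\alpha,\beta}=0$, inequality \eqref{main} gives the
familiar form $w_3^\beta\leq(\frac{\alpha^2}{6}+C)w_1^\beta$. Taking for $\sB$ an
Azumaya algebra gives the theorem for twisted sheaves.

We outline the argument. Choose a finite morphism $\pi:X\to\PP^n$. The direct
image of a tilt semistable object is usually not tilt semistable, and $\pi_*$
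does not even preserve the categories $\Coh^\beta$. Nevertheless, if $E$ is
semistable with $\nu_{\alpha,\beta}(E)=0$ and $\alpha$ is large, then $\pi_*E$
lies in the tilted category and
$$-2m<\nu_{\min}(\pi_*E)\leq\nu_{\max}(\pi_*E)<2m,$$
where $m$ depends only on $\pi_*\sO_X$. This bound on the instability of direct
images (Theorem 3) is the main new point, and it holds in every dimension and
characteristic. An inequality on $\PP^n$, applied to the Harder--Narasimhan
factors of $\pi_*E$, then gives a crude estimate $w_3^\beta\leq Kw_1^\beta$ for
bounded $\alpha$. Because $\ep$ is strictly larger than $\ep_0$, the right side
is at most a multiple of $\sqrt\Delta$. An estimate of that shape extends to all
$\alpha$ by induction on $\Delta$.

The induction on the discriminant comes from \cite{Ma} and \cite{BMS}. The term
$\sqrt\Delta$, and the fact that it survives this induction, come from
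\cite[\S2]{LLPZ}. Pushing forward to a projective space is also the principle of
\cite{Li}, but we use no existence theorem for Bridgeland stability conditions.
For $n=3$, the only substantial input is the classical Bogomolov inequality on
$\PP^3$.

\section{Preliminaries}
Let $P=\PP^n_k$ with $n\geq3$, and let $\sA$ be a coherent $\sO_P$-algebra in
which $\sO_P$ is central. By a module we mean a coherent left $\sA$-module. We
write $D^b(\sA)$ for the bounded derived category of modules, and
$\pi_*:D^b(\sA)\to D^b(P)$ for the forgetful functor. Since $P$ is smooth, $\pi_*$
has a left and a right adjoint on bounded derived categories:
$$\pi^*G=\sA\otimes^L_{\sO_P}G,\qquad \pi^!G=R\sHom_{\sO_P}(\sA,G).$$
Fix an integer $m\geq1$ for which there is an exact sequence of $\sO_P$-modules
\begin{equation}\label{pres}
\sV_1\to\sV_0\to\sA\to0,
\end{equation}
where $\sV_0$ and $\sV_1$ are direct sums of line bundles $\sO(-j)$ with
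$0\leq j\leq m$. Such a sequence exists when $\sA$ is $(m-1)$-regular
\cite[\S1.8]{Laz}. Everything below applies in particular to $\sA=\sO_P$.

Let $h$ be the hyperplane class. For $E\in D^b(\sA)$ define $v_i^\beta(E)$ by
$$e^{-\beta h}\,\ch(\pi_*E)=\sum_i v_i^\beta(E)h^i,$$
and put $v_i=v_i^0$. Torsion and codimension always refer to $P$. The slope of a
module is $\mu=v_1/v_0$, with $\mu=+\infty$ for torsion modules.

\begin{defn}
A nonzero module $E$ is slope semistable if $\mu(F)\leq\mu(E)$ for every nonzero
submodule $F$. We denote by $\sT_\beta$ (resp.\ $\sF_\beta$) the category of
modules whose Harder--Narasimhan slopes are all $>\beta$ (resp.\ $\leq\beta$).
\end{defn}

The torsion pair $(\sT_\beta,\sF_\beta)$ defines a t-structure on $D^b(\sA)$:
\begin{align*}
D_\beta^{\leq0}&=\{E:\ \sH^i(E)=0\text{ for }i>0,\ \ \sH^0(E)\in\sT_\beta\},\\
D_\beta^{\geq0}&=\{E:\ \sH^i(E)=0\text{ for }i<-1,\ \ \sH^{-1}(E)\in\sF_\beta\}.
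\end{align*}
We denote its heart by $\Coh^\beta(\sA)$ and its cohomology functors by
$\sH^i_\beta$. The function $v_1^\beta$ is nonnegative on the heart. For
$t\in\mathbb R$ put
$$d_{t,\beta}=v_2^\beta-\frac t2v_0.$$
The tilt slope of an object of the heart at $(t,\beta)$ is
$d_{t,\beta}/v_1^\beta$, and it is $+\infty$ when $v_1^\beta=0$.

\begin{defn}
A nonzero object $E\in\Coh^\beta(\sA)$ is $(t,\beta)$-semistable if no nonzero
subobject has larger tilt slope than $E$.
\end{defn}

In particular, a semistable object of finite tilt slope has no nonzero subobject
with $v_1^\beta=0$. We use the following known results on projective space. Part
(i) combines \cite[Theorem 3.2]{La} with \cite[Theorem 2.1]{MR} in positive
characteristic. Part (ii) is a special case of \cite[Theorem 1.1]{LLPZ}, and we
need it only for $n\geq4$.

\begin{thm}
\begin{itemize}
\item[(i)] In any characteristic, a slope semistable torsion free sheaf on $P$
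satisfies $v_1^2-2v_0v_2\geq0$.
\item[(ii)] If $\mathrm{char}(k)=0$, there is a constant $c\geq 0$ such that, for
all $t>0$ and $\beta\in\mathbb R$, every $(t,\beta)$-semistable object of
$\Coh^\beta(P)$ of tilt slope $0$ satisfies
$$v_3^\beta\leq\frac t6v_1^\beta+c\sqrt{v_1^2-2v_0v_2}.$$
\end{itemize}
\end{thm}

The first lemma is a form of the estimate used by Le Potier and Simpson (see
\cite[\S3.3]{HL}).

\begin{lem}
Let $E$ be a slope semistable module of finite slope $\mu$. Then the
Harder--Narasimhan slopes of $\pi_*E$ lie in $[\mu-m,\mu+m]$, and
$v_1^2-2v_0v_2+m^2v_0^2\geq0$ on $E$.
\end{lem}
\begin{proof}
Let $G_1,\dots,G_s$ be the Harder--Narasimhan factors of $\pi_*E$. The submodule
$\sA\cdot G_1$ is a quotient of $\sV_0\otimes G_1$, so $\mu(G_1)-m\leq\mu$. The
image of the nonzero $\sA$-linear map
$E\to\sHom(\sA,G_s)\subset\sV_0^\vee\otimes G_s$ shows that
$\mu\leq\mu(G_s)+m$. By Theorem 2(i),
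$$2v_2^\mu(E)=\sum_i2v_2^\mu(G_i)\leq\sum_iv_0(G_i)(\mu(G_i)-\mu)^2\leq m^2v_0(E).$$
Since $v_1^\mu(E)=0$, this is the required inequality.
\end{proof}

Consequently
\begin{equation}\label{shift}
\pi_*D^{\leq0}_\beta(\sA)\subset D^{\leq0}_{\beta-m}(P),\qquad
\pi_*D^{\geq0}_\beta(\sA)\subset D^{\geq0}_{\beta+m}(P).
\end{equation}
In the other direction there is no loss. If $\pi_*E$ lies in
$D_\beta^{\leq0}(P)$ (resp.\ $D_\beta^{\geq0}(P)$), then $E$ lies in
$D_\beta^{\leq0}(\sA)$ (resp.\ $D_\beta^{\geq0}(\sA)$), because submodules are
subsheaves.

From now on $\ep_0$ denotes a real number such that
\begin{equation}\label{bog}
v_1^2-2v_0v_2+\ep_0v_0^2\geq0\quad\text{for all slope semistable modules.}
\end{equation}
We may always take $\ep_0=m^2$, and on $P$ itself we take $\ep_0=0$. The next
three lemmas are standard for smooth varieties (see \cite[\S3]{BMT},
\cite[Appendix B]{BMS}, \cite[\S2]{LLPZ}), and \cite{LM} treats singular schemes.
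We include proofs that cover our setting.

\begin{lem}
Let $t>\ep_0$.
\begin{itemize}
\item[(i)] If $E\in\Coh^\beta(\sA)$ and $v_1^\beta(E)=0$, then
$d_{t,\beta}(E)\geq0$. Equality holds only when $E$ is a module supported in
codimension $\geq3$.
\item[(ii)] If $\beta$ is rational, then $\Coh^\beta(\sA)$ is noetherian and its
objects have Harder--Narasimhan filtrations at $(t,\beta)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The module $\sH^0(E)$ is supported in codimension $\geq2$, and
$d_{t,\beta}(\sH^0(E))$ is the degree of its cycle of codimension $2$. The module
$\sH^{-1}(E)$ is zero or slope semistable of slope $\beta$. In the second case
\eqref{bog} gives $d_{t,\beta}\leq\frac12(\ep_0-t)v_0<0$ on $\sH^{-1}(E)$.

(ii) Let $E_1\to E_2\to\cdots$ be epimorphisms. As $v_1^\beta$ is discrete, we
may assume that $v_1^\beta(E_i)$ and $\sH^0(E_i)$ are constant. The kernel $N_i$
of $E_1\to E_i$ then has $v_1^\beta=0$, and
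$$0\to\sH^{-1}(N_i)\to\sH^{-1}(E_1)\to\sH^{-1}(E_i)\to\sH^0(N_i)\to0$$
is exact. For large $i$ the module $M=\sH^{-1}(E_1)/\sH^{-1}(N_i)$ is independent
of $i$. The torsion free modules $\sH^{-1}(E_i)$ agree with $M$ outside
codimension $2$. They therefore form an increasing chain in the double dual of
$M$ over $\sO_P$, and this chain stops. So the category is noetherian. Together
with (i) and the discreteness of $v_1^\beta$, this formally implies the existence
of Harder--Narasimhan filtrations, as in \cite[Lemma 3.2.4]{BMT}.
\end{proof}

Part (ii) of the next lemma is Bertram's nested wall theorem (see \cite{Mac}).

\begin{lem}
Let $t>\ep_0$, and let $E$ be $(t,\beta)$-semistable of finite tilt slope $\nu$.
Put $\gamma=\beta+\nu$ and $R=\sqrt{t+\nu^2-\ep_0}$.
\begin{itemize}
\item[(i)] We have $\mu_{\min}(\sH^0(E))\geq\gamma+R$ and
$\mu_{\max}(\sH^{-1}(E))\leq\gamma-R$.
\item[(ii)] If $t'>\ep_0$ and $t'+(\beta'-\gamma)^2=t+\nu^2$, then $E$ is
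$(t',\beta')$-semistable of tilt slope $\gamma-\beta'$.
\item[(iii)] We have $v_1^\beta(E)\geq(R-|\nu|)\,|v_0(E)|$.
\end{itemize}
\end{lem}
\begin{proof}
Consider the additive function $B=v_2^\gamma-\frac12(t+\nu^2)v_0$. At every point
$(t',\beta')$ as in (ii) we have
$$B=d_{t',\beta'}-(\gamma-\beta')v_1^{\beta'}.$$
Hence $B(E)=0$, and $B\leq0$ on the subobjects of $E$ in $\Coh^\beta(\sA)$. By
\eqref{bog}, a slope semistable module $S$ with $|\mu(S)-\gamma|<R$ satisfies
\begin{equation}\label{neg}
B(S)\leq\tfrac12v_0(S)\bigl((\mu(S)-\gamma)^2-R^2\bigr)<0.
\end{equation}
Note that $|\beta-\gamma|<R$. If (i) failed, then $E$ would have a quotient $S$
or a subobject $S[1]$ with $S$ of this kind, which is impossible. This proves
(i). It follows that $E\in\Coh^{\beta'}(\sA)$ whenever $|\beta'-\gamma|<R$. The
affine function $\beta'\mapsto v_1^{\beta'}(E)$ is therefore positive on this
interval, which gives (iii).

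For (ii), let $F$ be a subobject of $E$ in $\Coh^{\beta'}(\sA)$, with quotient
$Q$. We claim that $B(F)\leq0$.

If $\beta'\geq\beta$, then $F\in\Coh^\beta(\sA)$, since
$\sH^{-1}(F)\subset\sH^{-1}(E)$. The kernel of $F\to E$ in $\Coh^\beta(\sA)$ is
$\sH^{-1}_\beta(Q)$, which is a module with slopes in $(\beta,\beta']$. The image
is a subobject of $E$. So $B(F)\leq0$ by \eqref{neg}.

If $\beta'<\beta$, then $Q\in\Coh^\beta(\sA)$, since $\sH^0(Q)$ is a quotient of
$\sH^0(E)$. Hence $\sH^0_\beta(F)$ is a subobject of $E$. The cone of
$\sH^0_\beta(F)\to F$ is a module with slopes in $(\beta',\beta]$. Again
$B(F)\leq0$.

Finally suppose that $v_1^{\beta'}(F)=0$. By the claim and Lemma 2(i), $F$ is a
module supported in codimension $\geq3$. Such a module has no nonzero map to $E$,
by semistability at $(t,\beta)$. So $F=0$, and (ii) follows.
\end{proof}

We call $(t+\nu^2,\gamma)$ the \emph{top point} of $E$, and
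$(\gamma-R,\gamma+R)$ its \emph{interval}; both depend on the point $(t,\beta)$
at which $E$ is considered. At its top point, $E$ is semistable of tilt slope
$0$. Substituting $v_2^\beta=\nu v_1^\beta+\frac t2v_0$ in the expansion of
$v_3^\gamma$, we find
\begin{equation}\label{top}
v_1^\gamma=v_1^\beta-\nu v_0,\qquad
v_3^\beta=v_3^\gamma+\frac{\nu^2}{2}v_1^\beta+\Bigl(\frac{\nu t}{2}+\frac{\nu^3}{6}\Bigr)v_0 .
\end{equation}
Suppose that $G$ and $Q$ are semistable of finite tilt slope, possibly at
different points, with intervals $(a,b)$ and $(a',b')$. Then
\begin{equation}\label{van}
a'<a<b'<b\quad\Longrightarrow\quad\Hom(G,Q)=0.
\end{equation}
Indeed, the two curves of Lemma 3(ii) then meet. At the meeting point both
objects are semistable, and $G$ has the larger tilt slope.

\begin{lem}
Let $\beta$ be rational and $\ep_0<t_0<t_1$. Suppose that $v_1^\beta(E)>0$, and
that $E$ is semistable at $(t_1,\beta)$ but not at $(t_0,\beta)$. Then there are
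$t\in(t_0,t_1]$ and an exact sequence $0\to E'\to E\to E''\to0$ of
$(t,\beta)$-semistable objects of the same finite tilt slope.
\end{lem}
\begin{proof}
For a subobject $F\subset E$, consider the affine function
$$\delta_F(t)=d_{t,\beta}(F)-\frac{v_1^\beta(F)}{v_1^\beta(E)}\,d_{t,\beta}(E).$$
We have $\delta_F(t_1)\leq0$ for all $F$, and the set $\Sigma$ of those $F$ with
$\delta_F(t_0)>0$ is not empty. Fix $t_2\in(\ep_0,t_0)$. The Harder--Narasimhan
filtration at $(t_2,\beta)$ bounds $\delta_F(t_2)$ from above, independently of
$F$. Hence the coefficients of $\delta_F$ are bounded for $F\in\Sigma$. They lie
in a discrete set, so only finitely many such functions occur.

Let $t$ be the largest of their zeros. Then $E$ is $(t,\beta)$-semistable, and
$\delta_F(t)=0$ for some $F\in\Sigma$. We have $v_1^\beta(E/F)>0$, since otherwise
$\delta_F(t_0)=-d_{t_0,\beta}(E/F)\leq0$. Let $E'$ be the inverse image in $E$ of
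the largest subobject of $E/F$ with $v_1^\beta=0$. Then
$0=\delta_F(t)\leq\delta_{E'}(t)\leq0$. So $E'$ and $E''=E/E'$ have the required
properties.
\end{proof}

\section{Proof of the main theorem}
We begin by bounding the instability of direct images. There is no restriction
here on the dimension or the characteristic.

\begin{thm}
Let $\beta$ be rational and $t>4m^2$. If $E\in\Coh^\beta(\sA)$ is
$(t,\beta)$-semistable of tilt slope $0$, then $\pi_*E\in\Coh^\beta(P)$, and the
tilt slopes of its Harder--Narasimhan factors at $(t,\beta)$ lie in $(-2m,2m)$.
\end{thm}
\begin{proof}
Apply Lemma 3(i) with $\ep_0=m^2$, so that $R=\sqrt{t-m^2}>m$. By Lemma 1, all
slopes of $\pi_*\sH^0(E)$ are $>\beta$ and all slopes of $\pi_*\sH^{-1}(E)$ are
$<\beta$. Thus $\pi_*E\in\Coh^\beta(P)$.

Put $\tau=\sqrt t>2m$. In this proof, semistability and tilt slopes refer to
$(t,\beta)$ unless stated otherwise. A semistable object on $P$ of finite tilt
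slope $\nu$ has the interval $(\beta+a(\nu),\beta+b(\nu))$, where
$$a(\nu)=\nu-\sqrt{t+\nu^2}<0<b(\nu)=\nu+\sqrt{t+\nu^2}.$$
Both functions are increasing, $a(-\nu)=-b(\nu)$, and $b(0)=\tau$. Since
$\tau>2m$, we have
\begin{equation}\label{ends}
a(2m)>-\tau+m,\qquad b(2m)>\tau+m.
\end{equation}
Tensoring with $\sO(j)$ takes a $(t,\beta)$-semistable object to a
$(t,\beta+j)$-semistable one, and translates its interval by $j$.

\smallskip
\emph{The upper bound.} Let $\sU$ be the category of all
$M\in D^{\leq0}_\beta(P)$ such that $\Hom(M,Q)=0$ for every semistable $Q$ of tilt
slope $\leq0$. It is closed under extensions. Moreover
\begin{equation}\label{U}
D^{\leq0}_{\beta-m}(P)[1]\subset\sU.
\end{equation}
Indeed, for $M$ in the left side we have
$\Hom(M,Q)=\Hom(\sH^{-1}(M),\sH^{-1}(Q))$. The slopes of the first sheaf are
$>\beta-m$, and those of the second are $\leq\beta-\tau$.

Suppose that the first Harder--Narasimhan factor $G\subset\pi_*E$ has tilt slope
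$\geq2m$. We claim that $G(-j)\in\sU$ for $0\leq j\leq m$. If the tilt slope of
$G$ is infinite, then $\sH^{-1}(G)=0$, because $\pi_*\sH^{-1}(E)$ has no subsheaf
of slope $\beta$. So $G$ is a sheaf supported in codimension $\geq2$, and the
claim is clear. Otherwise, by \eqref{ends}, the interval of $G(-j)$ has its left
end in $(\beta-\tau,\beta)$ and its right end above $\beta+\tau$. In particular
$G(-j)\in\Coh^\beta(P)$. The interval of a semistable $Q$ of tilt slope $\leq0$
has its left end $\leq\beta-\tau$ and its right end in $(\beta,\beta+\tau]$. So
the claim follows from \eqref{van}.

Let $\sK$ be the kernel of $\sV_0\to\sA$ in \eqref{pres}. There is an exact
triangle
$$\sV_0\otimes G\to\pi_*\pi^*G\to\sK\otimes^LG[1].$$
The complex $\sK\otimes^LG$ has no cohomology in positive degrees, and its
$\sH^0$ is a quotient of $\sV_1\otimes\sH^0(G)$. Hence it lies in
$D^{\leq0}_{\beta-m}(P)$. By the claim and \eqref{U}, we get
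$\pi_*\pi^*G\in\sU$. In particular $\pi^*G\in D^{\leq0}_\beta(\sA)$.

By adjunction there is a nonzero map $\pi^*G\to E$, and it factors through
$\sH^0_\beta(\pi^*G)$. Let $I\neq0$ be the image of $\sH^0_\beta(\pi^*G)\to E$ in
$\Coh^\beta(\sA)$. The cone of $\pi^*G\to I$ lies in $D^{\leq0}_\beta(\sA)[1]$. By
\eqref{shift} and \eqref{U}, the direct image of this cone lies in $\sU$.
Therefore $\pi_*I\in\sU$.

Since $\sH^{-1}(I)\subset\sH^{-1}(E)$, we also have
$\pi_*I\in D_\beta^{\geq0}(P)$. So $\pi_*I$ is a nonzero object of
$\Coh^\beta(P)$ whose Harder--Narasimhan factors all have positive, possibly
infinite, tilt slope. Then $I$ has positive tilt slope, which contradicts the
semistability of $E$.

\smallskip
\emph{The lower bound.} Let $\sU'$ be the category of all
$M\in D^{\geq0}_\beta(P)$ such that $\Hom(G,M)=0$ for every semistable $G$ of tilt
slope in $[0,+\infty]$. It is closed under extensions, and
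\begin{equation}\label{V}
D^{\geq0}_{\beta+m}(P)[-1]\subset\sU'.
\end{equation}
Indeed, for $M$ in the left side we have $\Hom(G,M)=\Hom(\sH^0(G),\sH^0(M))$. The
slopes of the first sheaf are $\geq\beta+\tau$, and those of the second are
$\leq\beta+m$.

Suppose that the last Harder--Narasimhan factor $Q$ of $\pi_*E$ has tilt slope
$\leq-2m$, and let $0\leq j\leq m$. By \eqref{ends}, the interval of $Q(j)$ has
its left end below $\beta-\tau$ and its right end in $(\beta,\beta+\tau)$. By
Lemma 3(ii), $Q(j)$ lies in $\Coh^\beta(P)$ and has no nonzero subobject with
$v_1^\beta=0$. Together with \eqref{van}, this gives $Q(j)\in\sU'$.

There is an exact triangle
$$R\sHom(\sK,Q)[-1]\to\pi_*\pi^!Q\to\sV_0^\vee\otimes Q.$$
The complex $R\sHom(\sK,Q)$ has no cohomology in degrees $<-1$, and its
$\sH^{-1}$ is a subsheaf of $\sV_1^\vee\otimes\sH^{-1}(Q)$. Hence it lies in
$D^{\geq0}_{\beta+m}(P)$. By \eqref{V} we get $\pi_*\pi^!Q\in\sU'$, and so
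$\pi^!Q\in D^{\geq0}_\beta(\sA)$.

Adjunction gives a nonzero map $E\to\sH^0_\beta(\pi^!Q)$. Let $J\neq0$ be its
image. There is an exact triangle $M\to J\to\pi^!Q$ with
$M\in D^{\geq0}_\beta(\sA)[-1]$. Thus $\pi_*J\in\sU'$, by \eqref{shift} and
\eqref{V}.

Since $\sH^0(J)$ is a quotient of $\sH^0(E)$, we also have
$\pi_*J\in D^{\leq0}_\beta(P)$. So $\pi_*J$ is a nonzero object of
$\Coh^\beta(P)$ whose Harder--Narasimhan factors all have negative tilt slope.
Then the quotient $J$ of $E$ has negative tilt slope, which is again a
contradiction.
\end{proof}

Now fix $\ep>\ep_0$, and put
$$w_0=v_0,\quad w_1^\beta=v_1^\beta,\quad w_2^\beta=v_2^\beta-\frac\ep2v_0,\quad
w_3^\beta=v_3^\beta-\frac\ep2v_1^\beta,$$
and $\Delta=v_1^2-2v_0v_2+\ep v_0^2$. We will see that these are the invariants of
the introduction, up to a translation of $\beta$ and $\ep$. For $t>\ep$ and an
object of finite tilt slope $\nu$ at $(t,\beta)$, define
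\begin{equation}\label{e}
e_{t,\beta}=w_3^\beta-\frac{(t-\ep)\Delta+4(w_2^\beta)^2}{6w_1^\beta}
=w_3^\beta-\frac{t-\ep}{6}w_1^\beta-\frac{2\nu}{3}w_2^\beta .
\end{equation}
With $\alpha^2=t-\ep$, inequality \eqref{main} says that
$e_{t,\beta}\leq C\sqrt\Delta$. Using \eqref{top}, one checks that
\begin{equation}\label{etop}
e_{t,\beta}=v_3^\gamma-\frac{t+\nu^2+2\ep}{6}\,v_1^\gamma,\qquad
\Delta=(v_1^\gamma)^2-(t+\nu^2-\ep)v_0^2,
\end{equation}
where $\gamma=\beta+\nu$. In particular $e_{t,\beta}(E)$ is constant along the
curve of Lemma 3(ii). If $E$ is semistable, then $v_1^\gamma\geq R|v_0|$, by Lemma
3(iii) at the top point. Hence
\begin{equation}\label{disc}
\Delta\geq\frac{\ep-\ep_0}{R^2}(v_1^\gamma)^2\geq(\ep-\ep_0)v_0^2,
\qquad\text{and so}\quad\Delta>0.
\end{equation}

\begin{lem}
Let $T>\ep$ and $K\geq0$. Assume that $v_3^\beta\leq Kv_1^\beta$ for all
$(t,\beta)$-semistable objects of tilt slope $0$, whenever $t$ and $\beta$ are
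rational and $\ep<t\leq T$. Put
$$C=\Bigl(K+\max\Bigl\{0,-\frac\ep2\Bigr\}\Bigr)\sqrt{\frac{T-\ep_0}{\ep-\ep_0}}.$$
Then $e_{t,\beta}(E)\leq C\sqrt{\Delta(E)}$ for all real $t>\ep$ and $\beta$, and
all $(t,\beta)$-semistable $E$ of finite tilt slope.
\end{lem}
\begin{proof}
By \eqref{etop} and \eqref{disc}, the conclusion holds for the objects and
parameters in the hypothesis.

Call $(t,\beta)$ \emph{bad} for $E$ if $t>\ep$, the object $E$ is
$(t,\beta)$-semistable of finite tilt slope, and the conclusion fails. The number
$v_1^2-2v_0v_2$ is an integer. So by \eqref{disc}, $\Delta$ takes only finitely
many values below any given bound on such semistable objects. If the lemma is
false, we can therefore choose an object $E$ with a bad point and with $\Delta(E)$
minimal.

We claim that if $(t_1,\beta)$ is bad for $E$ and $\beta$ is rational, then
$(t_0,\beta)$ is bad for every $t_0\in(\ep,t_1)$. By \eqref{e}, $e_{t,\beta}(E)$
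is a decreasing function of $t$. So it is enough to show that $E$ is
$(t_0,\beta)$-semistable. Otherwise take $t$, $E'$ and $E''$ from Lemma 4. The
three objects have the same tilt slope, so \eqref{e} gives
$$e_{t,\beta}(E)=e_{t,\beta}(E')+e_{t,\beta}(E'').$$
They also have the same top point. By \eqref{etop}, each of their discriminants
is the product of the two positive numbers
$v_1^\gamma\pm\sqrt{t+\nu^2-\ep}\,v_0$. The Cauchy--Schwarz inequality gives
$$\sqrt{\Delta(E')}+\sqrt{\Delta(E'')}\leq\sqrt{\Delta(E)}.$$
Both terms on the left are positive, so $E'$ and $E''$ satisfy the conclusion by
minimality. Then $e_{t_1,\beta}(E)\leq e_{t,\beta}(E)\leq C\sqrt{\Delta(E)}$, a
contradiction. This proves the claim.

Start from any bad point of $E$. Moving along the curve of Lemma 3(ii), we make
$\beta$ rational. By the claim, we can then make $t$ rational. Passing to the top
point, we get a rational bad point $(t,\beta)$ at which $E$ has tilt slope $0$.

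Choose a rational $t_0$ with $0<t_0-\ep\leq\frac14(t-\ep)$. The point
$(t_0,\beta)$ is bad, and the tilt slope of $E$ there is
$\nu=(t-t_0)v_0/(2v_1^\beta)$. Since $(v_1^\beta)^2\geq(t-\ep)v_0^2$, we have
$\nu^2\leq\frac14(t-\ep)$. The new top point $(t_0+\nu^2,\beta+\nu)$ is rational
and bad, and
$$t_0+\nu^2-\ep\leq\tfrac12(t-\ep).$$
After finitely many repetitions we reach a rational bad point with tilt slope $0$
and $t\leq T$. This contradicts the first sentence of the proof.
\end{proof}

For $n=3$, the proof of the next lemma is the usual argument with Euler
characteristics (compare \cite{BMS}, \cite{BMSZ}).

\begin{lem}
Assume that $n=3$ or $\mathrm{char}(k)=0$. There is a constant $c\geq0$ such
that, for all $t\geq1$ and $\beta\in\mathbb R$, every $(t,\beta)$-semistable
object of $\Coh^\beta(P)$ of tilt slope $0$ satisfies
$$v_3^\beta\leq\Bigl(\frac t6+c\Bigr)v_1^\beta.$$
For $n=3$ one can take $c=2$.
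\end{lem}
\begin{proof}
At tilt slope $0$ we have $v_1^2-2v_0v_2=(v_1^\beta)^2-tv_0^2$. So in
characteristic zero the first assertion follows from Theorem 2(ii).

Let $n=3$, in any characteristic, and let $\beta$ be rational and $t>0$. We first
recall why $\sO(j)$ for $j>\beta$ and $\sO(j)[1]$ for $j<\beta$ are
$(t,\beta)$-semistable. Let $\nu$ be the tilt slope of the object in question.
With the functions $a$ and $b$ from the proof of Theorem 3, we have
$\beta+b(\nu)=j$ in the first case and $\beta+a(\nu)=j$ in the second.

By Lemma 3(i), a semistable subobject of $\sO(j)$ of tilt slope $>\nu$ would be a
sheaf with all slopes $>j$, which is impossible. Likewise, a semistable quotient
of $\sO(j)[1]$ of tilt slope $<\nu$ would be the shift of a sheaf with all slopes
$<j$, which is impossible. By Lemma 2(i), $\sO(j)[1]$ can then be destabilized
only by a sheaf $S$ of finite length. But $\mathrm{Ext}^1(S,\sO(j))=0$.

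Now let $\frac12<t\leq1$, and let $G$ be $(t,\beta)$-semistable of tilt slope $0$.
Let $j$ be the integer with $y=\beta+2-j\in[0,1)$. Then $\sO(j)$ has positive tilt
slope and $\sO(j-4)[1]$ has negative tilt slope. Hence
$$H^0(G(-j))=0,\qquad H^2(G(-j))=\Hom(G,\sO(j-4)[1])^\vee=0.$$
The hypercohomology of $G(-j)$ lies in degrees $-1,\dots,3$, so Riemann--Roch
gives
$$0\geq\chi(G(-j))=v_3^\beta+yv_2^\beta+\Bigl(\frac{y^2}{2}-\frac16\Bigr)v_1^\beta+\frac{y^3-y}{6}v_0 .$$
We have $v_2^\beta=\frac t2v_0$, and $|v_0|\leq\sqrt2\,v_1^\beta$ by Lemma 3(iii).
Therefore
$$v_3^\beta\leq\tfrac16v_1^\beta+\tfrac12|v_0|\leq v_1^\beta.$$
Apply Lemma 5 to $\sA=\sO_P$ with $\ep_0=0$, $\ep=\frac12$ and $T=K=1$. By
\eqref{etop}, every semistable object of tilt slope $0$ with $t>\frac12$ satisfies
$v_3^\beta\leq(\frac{t+1}{6}+\sqrt2)v_1^\beta$. So $c=2$ works.
\end{proof}

\begin{lem}
Assume that $n=3$ or $\mathrm{char}(k)=0$. Let $t$ and $\beta$ be rational, and
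let $E\in\Coh^\beta(\sA)$ be $(t,\beta)$-semistable of tilt slope $0$.
\begin{itemize}
\item[(i)] If $t>4m^2$, then $v_3^\beta(E)\leq4(t+c)v_1^\beta(E)$.
\item[(ii)] For every $T>\ep$ there is $K$, independent of $t$, $\beta$ and $E$,
such that $v_3^\beta(E)\leq Kv_1^\beta(E)$ whenever $\ep<t\leq T$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $G$ be a Harder--Narasimhan factor of $\pi_*E$, of tilt slope $\nu$. By
Theorem 3, $|\nu|\leq\sqrt t$. Lemma 3(iii) on $P$ gives
$|v_0(G)|\leq3v_1^\beta(G)/\sqrt t$, and hence
$v_1^{\beta+\nu}(G)\leq4v_1^\beta(G)$. Apply Lemma 6 at the top point of $G$ and
use \eqref{top}. We obtain
$$v_3^\beta(G)\leq\Bigl(4\Bigl(\frac t3+c\Bigr)+\frac t2+2t\Bigr)v_1^\beta(G)\leq4(t+c)v_1^\beta(G).$$
Summing over the factors gives (i).

(ii) Put $\rho=\sqrt{\ep-\ep_0}$. By Lemma 3(i), the slopes of $\sH^{-1}(E)$ are
$\leq\beta-\rho$ and those of $\sH^0(E)$ are $\geq\beta+\rho$. So every subobject
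$F$ and every quotient $Q$ of $E$ satisfy
$$v_1^\beta(F)\geq-\rho\,v_0(F),\qquad v_1^\beta(Q)\geq\rho\,v_0(Q).$$
Fix a rational $t_1>\max\{T,4m^2\}$. Replacing $t$ by $t_1$ changes a finite tilt
slope by $-(t_1-t)v_0/(2v_1^\beta)$. Hence the Harder--Narasimhan factors $E_i$ of
$E$ at $(t_1,\beta)$ have rational tilt slopes $\nu_i$ with
$$|\nu_i|\leq\frac{t_1-\ep}{2\rho}.$$
By Lemma 3(iii), $|v_0(E_i)|/v_1^\beta(E_i)$ is bounded independently of $t$,
$\beta$ and $E$. Apply (i) at the top point of $E_i$ and use \eqref{top}. We get
$v_3^\beta(E_i)\leq Kv_1^\beta(E_i)$, where $K$ depends only on $\ep_0$, $\ep$,
$t_1$ and $c$. Summing over $i$ gives (ii).
\end{proof}

We can now complete the proof.

\begin{proof}[Proof of Theorem 1]
Replacing $H$ by $H^q$ multiplies $u_i$ by $q^{n-i}$. The statement is unchanged
if we also divide $\alpha$ and $\beta$ by $q$, and $\ep$ and $C$ by $q^2$. So we
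may assume that $H$ is very ample.

A general linear projection is a finite morphism $\pi:X\to P$ with
$\pi^*\sO(1)=H$. Put $\sA=\pi_*\sB$, where $\sB=\sO_X$ in the case of ordinary
sheaves. Then $\sB$-modules are the same as $\sA$-modules, and $\sA$ has the same
regularity as $\sB$. Riemann--Roch on $P$ gives
$$\sum_iu_ix^i\equiv\exp\Bigl(\frac{n+1}{2}x-\frac{n+1}{24}x^2\Bigr)\sum_iv_ix^i\pmod{x^4}.$$
So the invariants and categories of the introduction with parameters
$(\beta,\ep)$ are those of this section with parameters
$(\beta-\frac{n+1}{2},\ \ep+\frac{n+1}{12})$. We now use the latter
normalization. Admissibility means that $\ep>\ep_0$ for some $\ep_0$ satisfying
\eqref{bog}, and $\nu_{\alpha,\beta}$ is the tilt slope at $t=\alpha^2+\ep$.

If $w_1^\beta(E)=0$, then $w_0(E)\leq0$, and $w_2^\beta(E)\geq0$ by Lemma 2(i).
Hence $\Delta(E)\geq0$, and \eqref{main} is clear. If $w_1^\beta(E)>0$, then
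$\Delta(E)>0$ by \eqref{disc}. Lemma 7(ii) supplies the hypothesis of Lemma 5,
whose conclusion is \eqref{main}.

Finally, let $n=3$ and let $\sB$ be $(m-1)$-regular. Take $\ep_0=m^2$, $\ep=5m^2$
and $T=10m^2$. By Lemma 7(i) with $c=2$, we can take $K=48m^2$. Lemma 5 then
gives $C=\frac32K=72m^2$. In the normalization of the introduction, this value of
$\ep$ is $5m^2-\frac13$.
\end{proof}

\begin{rmk}
For threefolds, the explicit constants depend only on the regularity. They can
therefore be chosen uniformly in any projective family over a noetherian base,
including one of mixed characteristic. The order $m^2$ of $\ep$ cannot be
improved. Indeed, on an integral hypersurface of degree $m$ the sheaf $\sO_X$ is
slope stable and $(m-1)$-regular, and
$\pi_*\sO_X=\bigoplus_{j=0}^{m-1}\sO(-j)$. So \eqref{bog} forces
$\ep_0\geq(m^2-1)/12$.
\end{rmk}

\begin{rmk}
Taking $\sB=\mathcal{E}nd(V)$ for a vector bundle $V$ replaces the Hilbert
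polynomial of $E$ by that of $V\otimes E$. This allows any rational twist of the
slope. For example, let $X$ be smooth and irreducible, and choose $V$ with
$c_1(V)/\mathrm{rk}(V)\equiv K_X/2-D$ for a $\mathbb Q$-divisor $D$. Then
$\nu_{\alpha,\beta}$ is the usual tilt slope for $\ch^{D+\beta H}$, with
$\alpha^2$ translated by a constant. For smooth varieties in characteristic zero,
\cite[Theorem 1.1]{LLPZ} is sharper than Theorem 1 in two respects: it needs no
margin between $\ep$ and $\ep_0$, and its constant is independent of $D$.
\end{rmk}

\begin{rmk}
We do not prove Theorem 1 for $n\geq4$ in positive characteristic. The hypothesis
on $n$ and $k$ enters only through Lemma 6. So in the remaining case, the theorem
for all projective schemes of dimension $n$ is reduced to that lemma for the
single variety $\PP^n_k$.
\end{rmk}

\end{document}
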